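\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\arabic*., ref=\arabic*}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\cor}{\operatorname{cor}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bw}{\mathbf w}

\title{Surface subgroups in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gromov asked whether every one-ended hyperbolic group contains a closed surface group. For closed negatively curved manifolds, the good pants construction of Kahn and Markovi\'c, which also underlies the Ehrenpreis conjecture, has given a positive answer in the locally symmetric case. We give a positive answer for every pinching constant, in all sufficiently high dimensions: if the sectional curvatures lie in $[-a^2,-1]$ and the dimension is at least $5\cdot10^4a^2$, then the fundamental group contains a quasiconvex surface subgroup. More generally, it suffices that the fundamental group be hyperbolic and that the bottom of the spectrum of the universal cover be large compared with a lower Ricci bound. The surfaces are built by random gluing, and no mixing of a flow is used.
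\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main Results}
A \emph{surface subgroup} is a subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least two. Kahn and Markovi\'c glued good pants to find surface subgroups in closed hyperbolic $3$-manifolds \cite{KM1}, and then to prove the Ehrenpreis conjecture \cite{KM2}. Luo \cite{Luo} recently made the second construction effective. Both theorems close up a surface inside a given compact space (see \cite{Kas}). The central open problem of this kind is Gromov's question whether every one-ended hyperbolic group has a surface subgroup \cite{Bes}.

Good pants have since been used in rank one locally symmetric spaces \cite{Ham,KR} and in many spaces of higher rank \cite{KLM}. Other methods treat graphs of free groups \cite{Cal,Wil} and random groups \cite{CW}. The good pants method keeps the surface nearly straight, and it does so by using the symmetries of the ambient space. In dimensions above three we know of no published result that assumes only curvature bounds, even for quarter-pinched manifolds. We prove the following.

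\begin{theorem}[Pinched Surface Subgroup Theorem]\label{main}
Let $a\geq1$, and let $M$ be a closed Riemannian manifold of dimension $n\geq5\cdot10^4a^2$ whose sectional curvatures lie in $[-a^2,-1]$. Then $\pi_1(M)$ contains a quasiconvex surface subgroup.
\end{theorem}

The sectional curvature enters only through two weaker pieces of information. Let $\lambda_0$ denote the bottom of the $L^2$ spectrum of $-\Delta$ on the universal cover $\widetilde M$.

\begin{theorem}\label{spectral}
Let $M$ be a closed Riemannian manifold such that $\pi_1(M)$ is word-hyperbolic. Suppose that $\Ric\geq-K$ for some $K>0$, and that $\lambda_0\geq10^4K$. Then $\pi_1(M)$ contains a quasiconvex surface subgroup.
\end{theorem}

For comparison, in dimension at least three the inequality $\lambda_0\geq K$ forces $\widetilde M$ to have one end, by a theorem of Li and Wang \cite{LW}. We have not tried to optimize the constants. Our results do not settle Gromov's question for all negatively curved manifolds: they say nothing in low dimensions, and in dimension $n$ they allow $a$ only up to a multiple of $\sqrt n$.

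\subsection{Graphs with small correlation}
Theorem \ref{spectral} comes from a criterion that makes sense for any hyperbolic group. Let $A,B$ be measurable maps on a measure space $(Z,\nu)$, both with $\sigma$-finite distribution. We write $\cor(A,B)$ for the least number such that
\[
\int\phi(A)\psi(B)\,d\nu\leq\cor(A,B)\,\|\phi(A)\|_2\,\|\psi(B)\|_2
\]
for all $\phi,\psi\geq0$. This is the classical maximal correlation, except that our measures are infinite and no means are subtracted.

\begin{definition}[Weighted graph]
A \emph{weighted $\Gamma$-graph} $\cG$ consists of a set $V$, on which $\Gamma$ acts freely with finitely many orbits, and a symmetric invariant function $c:V\times V\to[0,\infty)$. We require each $c(v,\cdot)$ to have finite support and positive sum $m(v)$. Give $V^4$ the measure
\[
J(z_0,z_1,z_2,z_3)=\frac{c(z_0,z_1)\,c(z_1,z_2)\,c(z_2,z_3)}{m(z_1)\,m(z_2)},
\]
which describes three steps of the random walk. We put
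\[
\beta(\cG)=\cor\big((z_1,z_2),(z_0,z_3)\big).
\]
\end{definition}

Thus $\beta(\cG)$ is small when the ends of a path say little about its middle edge. This fails in an amenable graph, and it also fails in a tree.

\begin{theorem}[Correlation Criterion]\label{criterion}
Let $\Gamma$ be a word-hyperbolic group. If some weighted $\Gamma$-graph $\cG$ satisfies $\beta(\cG)\leq2^{-503}$, then $\Gamma$ contains a quasiconvex surface subgroup.
\end{theorem}

\subsection{Brownian motion has small correlation}
Brownian motion on $\widetilde M$ feels the non-amenability of the space after time $1/\lambda_0$. It sees the space as tree-like only after a time of order at least $1/K$. The next theorem exploits the range between these two times.

\begin{theorem}\label{heat}
Let $M$ be a closed Riemannian manifold with $\Ric\geq-K$, where $K>0$. There is a weighted $\pi_1(M)$-graph $\cG$ with
\[
\beta(\cG)\leq5e^{-\lambda_0/(24K)}.
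\]
\end{theorem}

\subsection{Proof of Theorems \ref{main} and \ref{spectral}}
Since $5e^{-10^4/24}<2^{-503}$, Theorem \ref{spectral} follows from Theorems \ref{criterion} and \ref{heat}. In the setting of Theorem \ref{main}, the group $\pi_1(M)$ is hyperbolic and we may take $K=(n-1)a^2$. McKean's inequality \cite{McK} gives $\lambda_0\geq(n-1)^2/4$. As $n-1\geq4\cdot10^4a^2$, we have $\lambda_0\geq10^4K$, and Theorem \ref{spectral} applies.\qed

\subsection{Outline of the paper}
We still have to prove Theorems \ref{criterion} and \ref{heat}. We make no attempt to keep the surface straight. Instead we let it wander at random, and show that it very rarely turns back.
\begin{enumerate}
\item Section 2 proves Theorem \ref{criterion} from three statements that are established later. The surface is assembled from randomly labelled ribbon graphs, each glued to mirror copies along its faces.
\item Section 3 proves a local-to-global principle in hyperbolic groups.
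\item Section 4 converts a weighted graph into a finite alphabet of permutations. This allows the edges of a graph with cycles to be labelled independently.
\item Section 5 proves the Good Chain Theorem, which bounds the probability of turning back.
\item Section 6 proves Theorem \ref{heat}.
\end{enumerate}
Several ideas are borrowed. Solving gluing equations by using each piece together with its mirror image is the doubling trick of \cite{KM1}. Modelling a group action by finite permutations is in the spirit of Bowen \cite{Bow}. Building a surface from long cells that meet along short segments goes back to Calegari and Walker \cite{CW}. Where \cite{KM1,KM2,Luo} use Hall's marriage theorem, we use the Lov\'asz local lemma for permutations.

\section{Constructing a closed surface}
In this section we prove Theorem \ref{criterion}, assuming the Alphabet Lemma, the Local-to-Global Lemma and the Good Chain Theorem. Fix a Cayley graph of $\Gamma$ with metric $d$, and put $\kappa=2^{-500}$.

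\subsection{Alphabets}
Suppose $\Gamma$ acts freely on the left of a set $\cV$, with finitely many orbits. Let $W$ be the group of permutations of $\cV$ that commute with $\Gamma$, acting on the right. An \emph{alphabet} is a nonempty finite set $\cA\subset W$ closed under inversion, and its elements are \emph{letters}. Give $\cV\times\cA^3$ the product of the counting measure and the uniform probability measure, and write its points as $(x,g_1,g_2,g_3)$.

\begin{lemma}[Alphabet Lemma]\label{alphabet}
Under the hypothesis of Theorem \ref{criterion}, there are $\cV$ and an alphabet $\cA$ such that
\begin{equation}\label{P}
\cor\big((xg_1,g_2),(x,g_1g_2g_3)\big)\leq\kappa.
\end{equation}
\end{lemma}

Fix such an alphabet. Choose a set $\cV_0$ of orbit representatives, and let $\pi:\cV\to\Gamma$ be the equivariant map sending $\cV_0$ to the identity. There is $L\geq1$ such that $d(\pi(x),\pi(xg))\leq L$ whenever $g$ is a product of at most four letters. From now on $\rho$ is a multiple of $6$, large in terms of all these data.

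\subsection{The pieces}
Let $\cT$ be the trivalent tree dual to the Farey tessellation. Each cusp determines a line in $\cT$, which we call a \emph{face}. Every edge lies on two faces. Two distinct faces are either disjoint or meet in exactly one edge.

The quotient of $\cT$ by the principal congruence subgroup of level $4$ is the $1$-skeleton of a cube, with its six square faces. Removing two opposite vertices leaves a hexagon, which we orient. At each vertex of the hexagon, \emph{mark} the corner formed by the outgoing edge of the hexagon and the edge leading to a removed vertex. Each square then has exactly one marked corner, and each edge belongs to exactly one marked corner.

Lift the marking to $\cT$. The \emph{marked vertices of a face} are the vertices of its marked corners. They divide the face into \emph{arcs} of four edges. We call the second and third edges of an arc \emph{inner}. By construction:
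\begin{enumerate}[label=(M\arabic*),ref=M\arabic*]
\item\label{M1} every vertex is a marked vertex of at most one face;
\item\label{M2} every edge is inner on one of its two faces.
\end{enumerate}
Let $N=4^\rho$, and let $Y$ be the quotient of $\cT$ by the principal congruence subgroup of level $N$. It inherits faces and arcs.

\begin{lemma}[Farey Lemma]\label{farey}
\leavevmode
\begin{enumerate}
\item $Y$ has at most $N^2$ faces, and at most $N^3$ vertices, edges and arcs in total. Each face is an embedded cycle of length $N$. Two distinct faces have at most one common edge.
\item Two distinct faces of $\cT$ at distance at most $\rho$ have distinct images in $Y$. If they have no common edge, neither do their images.
\end{enumerate}
\end{lemma}

\begin{proof}
The faces of $Y$ are the primitive vectors of $(\ZZ/N)^2$ up to sign. The oriented edges are the elements of $SL_2(\ZZ/N)/\pm1$, and the two columns give the two adjacent faces. This implies the first part.

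For the second part, move one of the two cusps to $1/0$. A Farey triangle at this cusp has denominators $0,1,1$. Passing to an adjacent triangle at most doubles the largest denominator. So the determinant of the two cusps is nonzero, with absolute value at most $2^\rho<N-1$. It is therefore nonzero modulo $N$, and it is $\pm1$ modulo $N$ only if it equals $\pm1$.
\end{proof}

An edge is determined by its two faces. Hence a geodesic of length at most $\rho$ in $\cT$ has distinct edges in $Y$. Likewise, an edge within distance $\rho$ of a face $\xi$, and not on $\xi$, does not project into the image of $\xi$.

A \emph{labelling} of $Y$ assigns a letter to each oriented edge, with inverse letters on opposite orientations. Let $\Omega$ be the set of labellings, with the uniform probability measure $\PP$. For a face $f$ and $\omega\in\Omega$, let $b_f(\omega)$ be the list of the products of the letters along the arcs of $f$. Put
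\[
\Omega_f(\omega)=\{\omega'\in\Omega: b_f(\omega')=b_f(\omega)\}.
\]

\begin{definition}[Gluing]
A \emph{gluing} is a nonempty finite set of labelled copies of $Y$, called \emph{pieces}, together with a fixed point free involution $\iota_f$ of this set for each face $f$. We require $\iota_f$ to preserve $b_f$.
\end{definition}

A gluing defines a $2$-complex $\Sigma$. For each pair $P,\iota_fP$, identify every marked vertex of $f$ in $P$ with the same vertex in $\iota_fP$. Then attach an octagon along each arc of $f$ in $P$ and its copy in $\iota_fP$.

Equivalently, thicken each piece to a surface with one boundary circle per face, glue these circles by the identity maps, and collapse a segment joining each marked vertex to its mirror image. The segments are disjoint by (\ref{M1}). So $\Sigma$ is a closed surface, and its components have negative Euler characteristic. The product of the letters around each octagon is trivial.

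The universal cover $\widetilde\Sigma$ of a component does not depend on the gluing. It is a tree of copies of $\cT$, in which a mirror copy is attached along every face of every copy.

\subsection{Routes and chains}
A \emph{window} is a vertex, an edge or an arc in a specified copy of $\cT$. Each window has a \emph{base vertex}. This is the window itself if it is a vertex, and otherwise one of its two ends, chosen once and for all in $Y$.

\begin{definition}[Route]
Let $p,q$ be vertices of two copies of $\cT$ in $\widetilde\Sigma$. Let $\cT_0,\dots,\cT_k$ be the shortest sequence of copies leading from the first to the second. Here $\cT_i$ is attached to $\cT_{i-1}$ along a face $\xi_i$, and $\xi_i\neq\xi_{i+1}$. Put $\xi_0=\{p\}$ and $\xi_{k+1}=\{q\}$. A \emph{route} from $p$ to $q$ lists windows of $\cT_0,\dots,\cT_k$ in turn. In $\cT_i$ it has two parts.
\begin{enumerate}
\item \emph{Crossing.} If $\xi_i$ and $\xi_{i+1}$ have a common edge, list this edge. Otherwise list the vertices of the shortest path from $\xi_i$ to $\xi_{i+1}$. Call the first and the last of these windows $B_i$ and $A_i$.
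\item \emph{Sliding} (for $i<k$). Choose arcs $\alpha,\alpha'$ of $\xi_{i+1}$ that contain $A_i$ and the mirror image of $B_{i+1}$ respectively. If $\alpha=\alpha'$, list $\alpha$. Otherwise list $\alpha$, then the marked vertices of $\xi_{i+1}$ from the end of $\alpha$ facing $\alpha'$ to the end of $\alpha'$ facing $\alpha$, and then $\alpha'$.
\end{enumerate}
A \emph{chain} $\bw=(w_0,\dots,w_\rho)$ is a segment of $\rho$ consecutive steps of a route.
\end{definition}

The base vertices of consecutive windows are joined by a path of at most four edges. From any window there are fewer than $16$ possible steps. We identify two chains if their first windows have the same image in $Y$ and they make the same steps. The number of chains is then at most
\begin{equation}\label{count}
N^3\,16^\rho=2^{10\rho}.
\end{equation}

Suppose a chain $\bw$ meets $k+1$ copies of $\cT$, and changes copy along faces with images $f_1,\dots,f_k$ in $Y$. Then $k\leq\rho$, and $f_i\neq f_{i+1}$ by the Farey Lemma. A \emph{labelling of $\bw$} is a sequence $(\omega_0,\dots,\omega_k)$ in $\Omega$ with $\omega_i\in\Omega_{f_i}(\omega_{i-1})$. We give it the probability
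\begin{equation}\label{law}
\frac1{|\Omega|}\prod_{i=1}^k\frac1{|\Omega_{f_i}(\omega_i)|}.
\end{equation}
Each $\omega_i$ is then uniformly distributed.

Given a labelling of $\bw$, choose a \emph{position} in $\cV$ for one vertex. All vertices of the $k+1$ copies then receive positions, by the rule that crossing an edge with letter $g$ changes $x$ to $xg$. Let $y_t\in\Gamma$ be the image under $\pi$ of the position of the base vertex of $w_t$. Then $d(y_t,y_{t+1})\leq L$.

\subsection{The Good Chain Theorem}

\begin{definition}[Backtracking]
A sequence $y_0,\dots,y_\rho$ in $\Gamma$ \emph{backtracks} if there are indices with $i\leq j<l$ or $i\geq j>l$ such that $|l-j|\geq\rho/6$ and $y_l$ lies within $\sqrt\rho$ of a geodesic from $y_i$ to $y_j$. A labelling of a chain is \emph{bad} if its sequence $(y_t)$ backtracks for some choice of position.
\end{definition}

\begin{lemma}[Local-to-Global Lemma]\label{l2g}
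For every sufficiently large $\rho$ there is a constant $C$ with the following property. If $y_0,\dots,y_s\in\Gamma$ satisfy $d(y_t,y_{t+1})\leq L$, and no $\rho+1$ consecutive terms backtrack, then $d(y_0,y_s)\geq s/\rho-C$.
\end{lemma}

\begin{theorem}[Good Chain Theorem]\label{goodchain}
If $\rho$ is sufficiently large, then for every chain $\bw$ the set $\mathrm{Bad}(\bw)$ of bad labellings has probability at most $2^{-16\rho}$.
\end{theorem}

\subsection{The Gluing Lemma}
We use the following form of the lopsided local lemma \cite{ES,LS}. See \cite{HS} for the case of several permutations.

\begin{lemma}[Local Lemma for Permutations]
Consider finitely many independent, uniformly random bijections between finite sets. Consider also finitely many events, each of which prescribes some values of these bijections. Call two events neighbours if they prescribe values of one bijection that have the same argument or the same image. Suppose that for each event the probabilities of its neighbours, itself included, add up to at most $1/4$. Then with positive probability none of the events occurs.
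\end{lemma}

\begin{lemma}[Gluing Lemma]
If $\rho$ is sufficiently large, there is a gluing in which no chain carries a bad labelling.
\end{lemma}

\begin{proof}
\textbf{Discarding dangerous pieces.} For $\omega\in\Omega$ define
\[
h(\omega)=\sum_{\bw}\sum_i\PP\big(\mathrm{Bad}(\bw)\mid\omega_i=\omega\big),
\]
where $i$ runs over the copies met by $\bw$. By \eqref{count} and the Good Chain Theorem, $\EE h\leq(\rho+1)2^{-6\rho}$. Put
\[
\theta=\frac{2^{-\rho}}{4(\rho+1)},\qquad \cB=\{h>\theta\},\qquad
\cB_f=\big\{\omega:\PP(\cB\mid\Omega_f(\omega))>\tfrac14\big\}.
\]
Markov's inequality gives $\PP(\cB)\leq4(\rho+1)^22^{-5\rho}$ and $\PP(\cB_f)\leq4\PP(\cB)$. There are at most $2^{4\rho}$ faces, so for large $\rho$
\begin{equation}\label{small}
|\cA|\sum_f\PP(\cB_f)\leq\tfrac14.
\end{equation}
In particular the set $\Omega'=\Omega\setminus(\cB\cup\bigcup_f\cB_f)$ is nonempty.

Let $\omega\in\Omega'$ and let $f$ be a face. The set $\Omega_f(\omega)$ is disjoint from $\cB_f$, and at most a quarter of it lies in $\cB$. For $f'\neq f$, the event $\cB_{f'}$ depends only on the letters on $f'$, and at most one of these lies on $f$. Hence $\PP(\cB_{f'}\mid\Omega_f(\omega))\leq|\cA|\,\PP(\cB_{f'})$. Together with \eqref{small} this gives
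\begin{equation}\label{half}
|\Omega_f(\omega)\cap\Omega'|\geq\tfrac12|\Omega_f(\omega)|.
\end{equation}

\textbf{Random gluing.} Take the free product of groups of order two, with one generator for each face of $Y$. It is residually finite, so it has a finite quotient $Q$ in which every nonempty reduced word of length at most $\rho$ is nontrivial. Our set of pieces is $Q\times\Omega'$.

For each face $f$, each pair $\{q,qf\}$ and each nonempty set $U$ of the form $\Omega_f(\omega)\cap\Omega'$, choose a uniformly random bijection between $\{q\}\times U$ and $\{qf\}\times U$. Make these choices independently. Together they define the involutions $\iota_f$.

For each chain $\bw$, each $q_0\in Q$, and each $(\omega_0,\dots,\omega_k)\in\mathrm{Bad}(\bw)$ with all terms in $\Omega'$, consider the event
\[
\iota_{f_i}(q_{i-1},\omega_{i-1})=(q_i,\omega_i)\quad(1\leq i\leq k),\qquad\text{where }q_i=q_0f_1\cdots f_i.
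\]
The case $k=0$ does not arise, since it would give $h(\omega_0)\geq1$. The elements $q_i$ are distinct, so the event prescribes one value of each of $k$ different bijections. By \eqref{half} its probability is at most $2^\rho\prod_i|\Omega_{f_i}(\omega_i)|^{-1}$.

Comparing with \eqref{law}, we see that the events involving a given piece $(q,\omega)$ have total probability at most $2^\rho h(\omega)\leq2^\rho\theta$. An event involves at most $\rho+1$ pieces, and neighbouring events have a piece in common. Since $(\rho+1)2^\rho\theta=1/4$, the Local Lemma provides a gluing in which none of the events occurs.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}
Take the gluing given by the Gluing Lemma, a component $\Sigma_0$ of its surface, and a vertex $p$ of the universal cover $\widetilde\Sigma$. The letters define a homomorphism $\mathrm{hol}:\pi_1(\Sigma_0)\to W$.

Fix $x\in\cV_0$. The orientation preserving elements of $\pi_1(\Sigma_0)$ whose holonomy preserves the orbit $\Gamma x$ form a subgroup $H$ of finite index. It is the fundamental group of a closed orientable surface of genus at least two. The formula
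\[
x\,\mathrm{hol}(\sigma)=\varphi(\sigma)\,x
\]
defines a homomorphism $\varphi:H\to\Gamma$. If we give $p$ the position $x$, then $\sigma p$ has the position $\varphi(\sigma)x$.

Let $\sigma\in H$, and take a route from $p$ to $\sigma p$. Its number of steps $s$ is at least a quarter of the distance from $p$ to $\sigma p$ in the $1$-skeleton. No chain in the route has a bad labelling, so the Local-to-Global Lemma gives $d(1,\varphi(\sigma))\geq s/\rho-C$.

The group $H$ acts properly and cocompactly on the $1$-skeleton of $\widetilde\Sigma$. Therefore $\varphi$ is a quasi-isometric embedding. Its kernel is finite, hence trivial, and its image is quasiconvex because $\Gamma$ is hyperbolic.\qed

\section{Preliminaries on hyperbolic geometry}
In this section we prove the Local-to-Global Lemma. Write $(u|v)_w$ for the Gromov product. Choose $\delta\geq1$ such that geodesic triangles in the Cayley graph are $\delta$-thin and
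\[
(u|v)_w\geq\min\{(u|z)_w,(z|v)_w\}-\delta
\]
for all $u,v,w,z$. Put $\eta=\delta\log_2(L\rho)+L+1$. By \cite[Proposition III.H.1.6]{BH}, if $0\leq j-i\leq\rho$, then each point of a geodesic $[y_i,y_j]$ lies within $\eta$ of some $y_t$ with $i\leq t\leq j$. Let $\rho$ be so large that $D=\sqrt\rho$ satisfies $D/2\geq2\eta+2\delta+1$.

\begin{proof}[Proof of Lemma \ref{l2g}]
Put $m=\rho/2$ and $r=\lfloor s/m\rfloor$. We may assume $r\geq3$. Define
\[
u_e=y_{em},\qquad d_e=d(u_e,u_{e+1}),\qquad a_e=(u_{e-1}|u_{e+1})_{u_e}.
\]
We first show that
\begin{equation}\label{gap}
a_e+a_{e+1}\leq d_e-D/2\qquad(1\leq e\leq r-2).
\end{equation}
Let $z,z'\in[u_e,u_{e+1}]$ be the points with $d(z,u_e)=a_e$ and $d(z',u_{e+1})=a_{e+1}$. Choose $l,l'\in[em,(e+1)m]$ with $d(z,y_l)\leq\eta$ and $d(z',y_{l'})\leq\eta$.

The point $z$ is within $\delta$ of $[u_{e-1},u_e]$, so $y_l$ is within $D$ of this geodesic. As there is no backtracking, $l-em<\rho/6$. In the same way $(e+1)m-l'<\rho/6$. Thus $l'-l>\rho/6$.

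If \eqref{gap} fails, then $z'$ is within $D/2$ of $[u_e,z]$. So $y_{l'}$ is within $D/2+2\eta+\delta\leq D$ of $[u_e,y_l]$. This is backtracking, and \eqref{gap} is proved.

Next, $(u_0|u_{e+1})_{u_e}\leq a_e+\delta$ for $1\leq e\leq r-1$. This is clear for $e=1$. If it holds for $e\leq r-2$, then \eqref{gap} gives
\[
(u_0|u_e)_{u_{e+1}}=d_e-(u_0|u_{e+1})_{u_e}\geq a_{e+1}+D/2-\delta>a_{e+1}+\delta.
\]
The four point inequality at $u_{e+1}$ then yields $(u_0|u_{e+2})_{u_{e+1}}\leq a_{e+1}+\delta$.

It follows that $d(u_0,u_{e+1})\geq d(u_0,u_e)+d_e-2a_e-2\delta$. Add these inequalities, and use \eqref{gap} together with $d_0\geq a_1$ and $d_{r-1}\geq a_{r-1}$. We obtain
\[
d(u_0,u_r)\geq(r-2)D/2-2(r-1)\delta\geq r-D.
\]
Since $d(u_r,y_s)\leq Lm$, the lemma follows.
\end{proof}

\section{Correlation and the Alphabet Lemma}
In this section we record the properties of $\cor$ that we need, and we construct the alphabet.

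\subsection{Basic properties}
The number $\cor(A,B)$ is the norm of the conditional expectation from $L^2$ functions of $B$ to $L^2$ functions of $A$. This description and the Cauchy--Schwarz inequality give the following.
\begin{enumerate}[label=(C\arabic*),ref=C\arabic*]
\item\label{C1} $\cor(A,B)\leq1$, and it does not increase when $A$ or $B$ is replaced by a function of itself.
\item\label{C2} If $A,B,C$ is a Markov chain, then $\cor(A,C)\leq\cor(A,B)\cor(B,C)$.
\item\label{C3} If $Z_0\subset Z$ has conditional probability at most $\epsilon$ given any value of $A$, or given any value of $B$, then
\[
\int_{Z_0}\phi(A)\psi(B)\,d\nu\leq\sqrt\epsilon\,\|\phi(A)\|_2\|\psi(B)\|_2.
\]
\end{enumerate}
Suppose that \eqref{P} holds, and let $g_4$ be a fourth independent letter. Then (\ref{C1}) and (\ref{C2}) show that each of the numbers
\begin{equation}\label{three}
\cor(x,xg_1),\quad\cor(x,xg_1g_2g_3g_4),\quad\cor\big((xg_1,g_2),(x,g_1g_2g_3g_4)\big)
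\end{equation}
is at most $\kappa$.

\subsection{Proof of the Alphabet Lemma}
A small change of the nonzero weights makes them rational and leaves $\beta=\beta(\cG)\leq2^{-502}$. Scaling all weights does not change $\beta$. So we may assume that they are integers, all multiplied by a common large integer $T$.

Let
\[
\cV=\{(v,w,i):v,w\in V,\ 1\leq i\leq c(v,w)\}.
\]
We say that $x=(v,w,i)$ lies \emph{over} $\bar x=v$. There are $m(v)$ points over $v$. Let $W_0\subset W$ be the finite subgroup of elements preserving every fibre. Since $\Gamma$ acts freely on $V$, the group $W_0$ is a product of full symmetric groups, one for each orbit in $V$.

Let $\cA$ be the set of $g\in W$ that send exactly $c(v,w)$ points over $v$ to points over $w$, for all $v,w$. This set is finite and closed under inversion. It contains the map $(v,w,i)\mapsto(w,v,i)$, and it is invariant under multiplication by $W_0$ on both sides.

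\textbf{Typical triples.} For letters $g_1,g_2,g_3$ and $z\in V^4$, let $n(z)$ be the number of points $x$ such that $x,\ xg_1,\ xg_1g_2,\ xg_1g_2g_3$ lie over $z_0,z_1,z_2,z_3$. Let $E$ be the event that
\[
\tfrac34J(z)\leq n(z)\leq\tfrac32J(z)\qquad\text{for all }z.
\]
Fix $g_2$. It sends $c(z_1,z_2)$ points over $z_1$ to points over $z_2$. Among the $m(z_1)$ points over $z_1$, those that $g_1$ brings from over $z_0$ form a uniformly random subset of size $c(z_0,z_1)$. The analogous statement holds, independently, for $g_3$ and the points over $z_2$.

Thus, when $J(z)>0$, the ratio $n(z)/J(z)$ tends to $1$ in probability as $T\to\infty$, uniformly in $g_2$. There are finitely many such $z$ up to the action of $\Gamma$, and $n(z)=0$ for all other $z$. We choose $T$ so that $\PP(E^c\mid g_2)\leq2^{-1002}$ for every $g_2$.

\textbf{Averaging.} Put $g=g_1g_2g_3$, and let $\phi,\psi\geq0$. We have to bound
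\[
\EE\sum_x\phi(xg_1,g_2)\,\psi(x,g).
\]
By (\ref{C3}), the event $E^c$ contributes at most $2^{-501}\|\phi\|_2\|\psi\|_2$. On $E$ we use two symmetries. For $\sigma\in W_0\cap g_2W_0g_2^{-1}$ and $\tau\in W_0\cap gW_0g^{-1}$, the substitutions
\[
(g_1,g_3)\mapsto(g_1\sigma,\ g_2^{-1}\sigma^{-1}g_2\,g_3),\qquad
(g_1,g_3)\mapsto(\tau g_1,\ g_3\,g^{-1}\tau^{-1}g)
\]
permute the triples with given $g_2$ and $g$. They preserve the function $n$, and hence the event $E$.

Averaging over $\sigma$ replaces $\phi(y,g_2)$ by its mean $\bar\phi$ over all $y$ with the same pair $(\bar y,\overline{yg_2})$. Averaging over $\tau$ then replaces $\psi(x,g)$ by its mean $\bar\psi$ over all $x$ with the same pair $(\bar x,\overline{xg})$. For a fixed triple in $E$, the new sum is
\begin{align*}
\sum_zn(z)\,\bar\phi(z_1,z_2)\,\bar\psi(z_0,z_3)
&\leq\tfrac32\beta\Big(\sum J\bar\phi^2\Big)^{1/2}\Big(\sum J\bar\psi^2\Big)^{1/2}\\
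&\leq2\beta\Big(\sum n\bar\phi^2\Big)^{1/2}\Big(\sum n\bar\psi^2\Big)^{1/2}\\
&\leq2\beta\Big(\sum_y\phi(y,g_2)^2\Big)^{1/2}\Big(\sum_x\psi(x,g)^2\Big)^{1/2}.
\end{align*}
Taking expectations and applying the Cauchy--Schwarz inequality, we find that $E$ contributes at most $2\beta\|\phi\|_2\|\psi\|_2$. Since $2\beta+2^{-501}\leq\kappa$, this proves \eqref{P}.\qed

\section{Proof of the Good Chain Theorem}
In this section we show that the windows of a chain carry a Markov chain whose correlations decay quickly.

Fix a chain $\bw$. Let $Z$ be the set of pairs consisting of a labelling of $\bw$ and a position of the base vertex of $w_0$. Let $\nu$ be the product of the probability \eqref{law} and the counting measure. Letters are permutations, so we get the same measure if we record the position of any other vertex instead.

The \emph{state} $S_t$ is the position of the base vertex of $w_t$, together with the letter on $w_t$ if $w_t$ is an edge, or the product of the letters along $w_t$ if it is an arc. The state of an edge or an arc determines the positions of both its ends.

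\subsection{The Markov property}

\begin{lemma}[Markov Lemma]
The states $S_0,\dots,S_\rho$ form a Markov chain with respect to $\nu$.
\end{lemma}

\begin{proof}
The law \eqref{law} can be sampled as follows. The letters of $\omega_0$ are independent and uniform. To pass from $\omega_{i-1}$ to $\omega_i$, redraw the four letters on each arc of $f_i$ conditionally on their product, and draw all letters off $f_i$ afresh.

Consider the steps that the chain makes inside the $i$-th copy of $\cT$. They involve edges of the crossing path, and edges of some consecutive arcs of the face along which the chain slides. These edges have distinct images in $Y$, by the Farey Lemma, the remarks following it, and the inequality $4\rho+8<N$.

For $i\geq1$ the same results show that none of these edges lies on $f_i$. The only exception occurs when the crossing is a single edge, and then that edge is the first window in the copy. So, apart from this edge, their letters are independent and uniform. They are also independent of all states up to and including the first one in the copy. For $i=0$ the same holds for all letters outside the window $w_0$.

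Now each step inside the copy computes the next state from the present state and from letters that have not been used before:
\begin{enumerate}
\item a step of the crossing path uses the edge that it traverses;
\item the step from $A_i$ to $\alpha$ uses the edges of $\alpha$ other than $A_i$;
\item the step from $\alpha$ to one of its ends uses no letters;
\item a step between marked vertices uses the arc between them;
\item the step from a marked vertex to $\alpha'$ uses the edges of $\alpha'$.
\end{enumerate}
The remaining kind of step goes from $\alpha'$ to the window $B_{i+1}$ of the next copy. It uses the present state and the redrawn letters of $\alpha'$. Given the whole past, the law of these letters depends only on their product, which is part of the present state.
\end{proof}

\subsection{Decay of correlations}

\begin{lemma}[Decay Lemma]
For all $j,l$ we have $\cor(S_j,S_l)\leq\kappa^{\lfloor|l-j|/5\rfloor}$.
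\end{lemma}

\begin{proof}
Call a step \emph{contracting} if it is a step of a crossing path, a step between marked vertices in a slide, or a step in either direction between an arc and one of its inner edges. The letters of each single $\omega_i$ are independent and uniform. So the correlation across a contracting step is one of the three numbers in \eqref{three}, after reversing the arc if necessary. It is therefore at most $\kappa$.

In any copy of a route other than the first and the last, the crossing is either a path with at least one step, or a single edge. In the second case the steps into and out of this edge involve arcs on its two different faces. By (\ref{M2}), one of these two steps is contracting.

Hence a run of steps that are not contracting lies between $A_i$ and $B_{i+1}$ for a single $i$. Such a run has at most four steps. So any five consecutive steps include a contracting one, and the lemma follows from (\ref{C1}), (\ref{C2}) and the Markov Lemma.
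\end{proof}

\subsection{Proof of Theorem \ref{goodchain}}
Fix indices $i,j,l$ as in the definition of backtracking. Suppose that they witness backtracking for some labelling and some position. By equivariance, we may assume that the base vertex of $w_j$ has its position in $\cV_0$. The part of $Z$ where this last condition holds has measure $|\cV_0|$.

Condition on the states with indices between $i$ and $j$, and let $a$ be the value of $S_j$. Then $\nu(S_j=a)\geq|\cA|^{-4}$. The points $y_i,y_j$ are now fixed, and their distance is at most $L\rho$. All geodesics between them lie within $\delta$ of one another. So backtracking forces the position $x_l$ of the base vertex of $w_l$ into a fixed set $U\subset\cV$ with $|U|\leq e^{C\sqrt\rho}$. Here $C$ does not depend on $\rho$ or $\bw$.

The Markov property holds in both directions of time, and $\nu(x_l\in U)=|U|$. So the conditional probability of backtracking is at most
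\[
\frac{\nu(S_j=a,\ x_l\in U)}{\nu(S_j=a)}
\leq\cor(S_j,S_l)\left(\frac{|U|}{\nu(S_j=a)}\right)^{1/2}
\leq\kappa^{\lfloor\rho/30\rfloor}\,|\cA|^2\,e^{C\sqrt\rho}.
\]
Summing over the indices, we get
\[
\PP(\mathrm{Bad}(\bw))\leq(\rho+1)^3\,|\cV_0|\,|\cA|^2\,e^{C\sqrt\rho}\,2^{-500\lfloor\rho/30\rfloor}.
\]
Since $500/30>16$, this is at most $2^{-16\rho}$ for large $\rho$.\qed

\section{The heat kernel}
In this section we prove Theorem \ref{heat}. We first bound the correlation for Brownian motion on $X=\widetilde M$, and then discretize.

Let $P_s=e^{s\Delta}$, with kernel $p_s$. This kernel is positive and symmetric, and it has integral one in each variable. The lower Ricci bound gives the Bakry--\'Emery gradient estimate \cite[Chapter 3]{BGL}
\begin{equation}\label{BE}
|\nabla P_sF|\leq e^{Ks}P_s|\nabla F|.
\end{equation}
Put $t=1/(6K)$, $p=p_t$ and $\beta_0=e^{-\lambda_0/(24K)}$. In this section $d$ is the Riemannian distance. Since $M$ is compact, the bounds of Li--Yau \cite{LY} and Cheeger--Yau \cite{CY} give a constant $C$ with
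\begin{equation}\label{gauss}
C^{-1}e^{-d(x,y)^2/(3t)}\leq p(x,y)\leq Ce^{-d(x,y)^2/(5t)}.
\end{equation}

\subsection{The Two-Point Lemma}
Give $X^4$ the measure $\mathbf J$ with density $p(x_0,x_1)\,p(x_1,x_2)\,p(x_2,x_3)$.

\begin{lemma}[Two-Point Lemma]
With respect to $\mathbf J$, we have
\[
\cor\big((x_1,x_2),(x_0,x_3)\big)\leq\beta_0.
\]
\end{lemma}

\begin{proof}
Let $\psi\geq0$ be a nonzero smooth function with compact support on $X\times X$. For $0\leq s\leq t$ put
\[
\psi_s=(P_s\otimes P_s)\psi,\qquad\tau=3t-2s,\qquad I(s)=\iint\psi_s^2\,p_\tau\,dx\,dy.
\]
Then $I(0)$ is the squared norm of $\psi(x_0,x_3)$. Also, $I(t)$ is the squared norm of its conditional expectation given $(x_1,x_2)$. By density, it suffices to prove that $I(t)\leq\beta_0^2I(0)$.

We have $\partial_s\psi_s=(\Delta_x+\Delta_y)\psi_s$ and $2\partial_\tau p_\tau=(\Delta_x+\Delta_y)p_\tau$. The function $\psi_s$ and its derivatives are square integrable. By cocompactness, $p_\tau$ and its derivatives are bounded for $t\leq\tau\leq3t$. We may therefore integrate by parts, which gives
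\begin{equation}\label{deriv}
I'(s)=-2\int(F+G)\,dx,
\end{equation}
where
\[
F(x)=\int|\nabla_x\psi_s|^2p_\tau\,dy,\qquad G(x)=\int|\nabla_y\psi_s|^2p_\tau\,dy.
\]

For $s>0$ define a positive function $u$ on $X$ by
\[
u(x)^2=\int\psi_s(x,y)^2p_\tau(x,y)\,dy=P_\tau\big(\psi_s(x,\cdot)^2\big)(x).
\]
Then $\int u^2=I(s)$. Differentiate the right side in its two occurrences of $x$, and use \eqref{BE} for the second one. This gives
\[
u|\nabla u|\leq\int\psi_s|\nabla_x\psi_s|\,p_\tau\,dy+e^{K\tau}\int\psi_s|\nabla_y\psi_s|\,p_\tau\,dy
\leq u\big(\sqrt F+e^{K\tau}\sqrt G\big).
\]
Since $2K\tau\leq1$, we get $|\nabla u|^2\leq(1+e)(F+G)\leq4(F+G)$. By the definition of $\lambda_0$ and \eqref{deriv},
\[
\lambda_0I(s)\leq\int|\nabla u|^2\leq-2I'(s).
\]
Hence $I(t)\leq e^{-\lambda_0t/2}I(0)=\beta_0^2I(0)$.
\end{proof}

\subsection{Proof of Theorem \ref{heat}}
Fix $\epsilon>0$ with $2\sqrt\epsilon\leq\beta_0$. We will choose large numbers $R_1$, $R_2$, $R$ in this order, and then a small number $r\leq1$.

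Partition $M$ into finitely many Borel sets of positive volume and of diameter at most $r$, where $r$ is less than the injectivity radius. Let $V$ be the set of their lifts to $X$. The group $\pi_1(M)$ acts freely on $V$. Write $|v|$ for the volume of $v\in V$, and $d(v,w)$ for the distance between the sets $v$ and $w$. Define
\[
c(v,w)=\iint_{v\times w}p\quad\text{if }d(v,w)\leq R,\qquad c(v,w)=0\quad\text{otherwise}.
\]
For large $R$ we have $0.99|v|\leq m(v)\leq|v|$. For small $r$, the function $p$ varies by a factor of at most $1.01$ on each set $v\times w$ with $d(v,w)\leq R$.

Let $\bar J$ be the image of $\mathbf J$ in $V^4$. Call $z\in V^4$ \emph{allowed} if its three steps have length at most $R$. Then $J$ is supported on the allowed paths, and on these paths
\begin{equation}\label{compare}
\tfrac12\bar J\leq J\leq2\bar J.
\end{equation}
Let $\phi,\psi\geq0$. We split the sum $\sum_zJ(z)\phi(z_1,z_2)\psi(z_0,z_3)$ into three parts.

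\textbf{Long outer steps.} Consider the paths with $d(z_0,z_1)>R_1$ or $d(z_2,z_3)>R_1$. If $R_1$ is large, they have conditional probability at most $\epsilon$ given any $(z_1,z_2)$. By (\ref{C3}) they contribute at most $\sqrt\epsilon\,\|\phi\|_J\|\psi\|_J$.

\textbf{Short outer steps and distant ends.} Consider the remaining allowed paths with $D=d(z_0,z_3)>R_2$, and fix $(z_0,z_3)$. Such paths exist only if $D\leq R+2R_1+4$. By \eqref{gauss} and \eqref{compare}, their total mass is at most
\[
2C\,|z_0||z_3|\,e^{-(D-2R_1-4)^2/(5t)}.
\]
For comparison, take $x_1,x_2$ within distance $1$ of the two points that trisect a shortest geodesic from $x_0$ to $x_3$. The resulting steps have length at most $D/3+3$. This is at most $R$ once $R\geq R_1+7$. So the total $J$-mass of all paths with ends $(z_0,z_3)$ is at least
\[
C_1^{-1}|z_0||z_3|\,e^{-(D/3+3)^2/t},
\]
where $C_1$ depends only on $M$ and $t$. Since $1/9<1/5$, the ratio of the two bounds is at most $\epsilon$ if $R_2$ is large. By (\ref{C3}), this part also contributes at most $\sqrt\epsilon\,\|\phi\|_J\|\psi\|_J$.

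\textbf{The main part.} For the paths that are left, we may assume that $\phi$ is supported on pairs at distance at most $R$, and $\psi$ on pairs at distance at most $R_2$. Then $\|\phi\|_{\bar J}=\|\phi\|_J$, because both measures give the middle pair the mass $c(z_1,z_2)$.

Now fix ends $(z_0,z_3)$ at distance at most $R_2$. The $\bar J$-mass of all paths with these ends is at least $C_2^{-1}|z_0||z_3|$, where $C_2$ does not depend on $R$ or $r$. By \eqref{gauss}, the paths that are not allowed have $\bar J$-mass at most $3Ce^{-R^2/(5t)}|z_0||z_3|$. So for large $R$ the allowed paths carry at least half of the mass, and \eqref{compare} gives $\|\psi\|_{\bar J}\leq2\|\psi\|_J$. By \eqref{compare} and the Two-Point Lemma, this part contributes at most
\[
2\beta_0\|\phi\|_{\bar J}\|\psi\|_{\bar J}\leq4\beta_0\|\phi\|_J\|\psi\|_J.
\]

Adding the three parts, we find $\beta(\cG)\leq4\beta_0+2\sqrt\epsilon\leq5\beta_0$ for the weighted graph $\cG=(V,c)$.\qed

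\end{document}
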